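\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{para}[thm]{}
\numberwithin{equation}{thm}
\renewcommand{\labelenumi}{{\rm(\arabic{enumi})}}

\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\tR}{\widetilde{\mathbb R}}
\newcommand{\tC}{\widetilde{\mathbb C}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hX}{\widehat X}
\newcommand{\coh}{{\rm H}}
\newcommand{\gp}{^{\rm gp}}
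\newcommand{\del}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\kernel}{Ker}
\DeclareMathOperator{\lie}{Lie}
\DeclareMathOperator{\tr}{Tr}

\begin{document}

\title{Polarizations on limiting mixed Hodge structures\\ without projectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\footnotetext[0]{2020 {\itshape Mathematics Subject Classification}.
Primary 14C30; Secondary 14A21, 14D07, 32J27, 32S35.}

\begin{abstract}
Let $X$ be a compact K\"ahler space which is log smooth, saturated and vertical over an fs log point of any rank. We prove that its log de Rham cohomology groups, with coefficients in any polarized variation of log Hodge structure, are polarized mixed Hodge structures. The direct image theorem for K\"ahler morphisms of this type over an arbitrary base follows. The proof uses harmonic forms over a non-archimedean ordered field, and it also covers certain spaces with non-K\"ahler components. We show that a class which is only K\"ahler on each component does not suffice.
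\end{abstract}

\section*{Introduction}

\begin{para}
Steenbrink \cite{St} put mixed Hodge structures on the relative log de Rham cohomology groups of a projective log deformation. Fujisawa \cite[Theorem 8.16]{F14} proved that an ample invertible sheaf polarizes them in the sense of Cattani--Kaplan--Schmid \cite{CKS}. Since a log deformation need not be smoothable, this is not a consequence of Schmid's theory \cite{Sch}.

Fujisawa's theorem is a case of a general problem: to show that a projective, log smooth, saturated and vertical morphism yields polarized log Hodge structures. Kato--Matsubara--Nakayama \cite{KMN} solved it over a log smooth base. Fujisawa--Nakayama solved it over a base of log rank at most one \cite{FN15,FN20} and, using \cite{F20}, for semistable morphisms \cite{FN23}. The latter papers treat constant coefficients. They suggest that projectivity could be weakened to a condition of K\"ahler type (\cite[Remark 2.6.1]{FN20}, \cite[Remark 1.5]{FN23}). For actual one-parameter degenerations with K\"ahler components, the Hodge theory of the nearby fibers is studied in \cite{Chen,Sano}.
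\end{para}

\begin{para}
In this article we remove the projectivity, together with the restrictions on the base, on the local shape of the morphism and on the coefficients. Let $X$ be proper, log smooth, saturated and vertical over an fs log point, and let $V$ be a polarized variation of log Hodge structure on $X$. Theorem \ref{main} states that a K\"ahler class of $X$ gives the $E_1$-degeneracy of the Hodge spectral sequence, the hard Lefschetz theorem, and polarized mixed Hodge structures on all the groups $\coh^q(X,V_{\cO}\otimes\omega_{X/\ast})$. These generate nilpotent orbits for the whole monodromy cone. Theorem \ref{relative} is the resulting direct image theorem over an arbitrary fs log analytic space.

Both theorems hold for a wider family of classes, which we call asymptotically K\"ahler. A space with such a class may have components with odd first Betti number, for instance Hopf surfaces (Example \ref{hopf}). Then the strata do not carry the Hodge structures from which Steenbrink's construction starts.

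One might hope that a class in $\coh^2(X,\bR)$ which is K\"ahler on each irreducible component is enough, since the arguments of \cite{GNA,Sa} on the weight spectral sequence use nothing more. This is false. In Example \ref{torus} there is an integral class which is ample on every component, but $\coh^1$ admits no polarization at all. When the components are smooth, the only obstruction for a given class is its image in $\coh^2(X,\cO_X)$ (Corollary \ref{criterion}).
\end{para}

\begin{para}
The proof uses neither the weight spectral sequence nor semistable reduction. Locally $X$ has smoothings with a parameter $t$. Their fibers fit together up to errors bounded by a positive power of $|t|$, while the relevant metrics are bounded by powers of $|\log|t||$. Modulo such errors the fibers form one compact K\"ahler manifold, whose differential forms are a vector space over Robinson's asymptotic field \cite{Rob}. We show that these forms compute the cohomology of $X$, and we develop harmonic theory for them. The parameter may tend to zero in an irrational direction. This matters, because positivity cannot be tested on rational directions alone, by an example of Kato \cite[4.5]{FN23}.

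Robinson's field was applied to forms on degenerating families by Ducros--Hrushovski--Loeser \cite{DHL}, with the scale $|t|$ in place of our logarithmic scale. Quotients of moderate by negligible families go back to Colombeau \cite{Col}, and smooth forms of logarithmic growth appear in \cite{KMN}.

Section \ref{prelim} states the known results which we use. Section \ref{forms} constructs the sheaf of asymptotic forms. Sections \ref{dolbeault} and \ref{coefficients} compare its cohomology with that of $X$, and Section \ref{harmonic} treats harmonic forms. Section \ref{classes} discusses K\"ahler classes and the two examples. The main results are proved in Section \ref{results}.
\end{para}

\section{Preliminaries}\label{prelim}

\begin{para}\label{signature}
We write $i=\sqrt{-1}$, $\epsilon(a)=(-1)^{a(a-1)/2}$, $W[k]_m=W_{m-k}$ and $F[k]^p=F^{p+k}$. A polarization of a real Hodge structure of weight $w$ is a $(-1)^w$-symmetric real form $S$ with $S(F^p,F^{w-p+1})=0$ and $S(Cv,\overline v)>0$ for $v\ne0$, where $C$ is the Weil operator. For given $S$ and Hodge numbers, $D$ denotes the classifying space and $\check D$ its compact dual.

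Set $S^h(v,v')=i^{-w}S(v,\overline{v'})$. A filtration $F\in\check D$ lies in $D$ if and only if $S^h$ is nondegenerate on every $F^p$, with
\[
\sum_{a\ge p,\ a\text{ even}}\dim\gr_F^a
\]
positive eigenvalues. In this case the component of type $(p,w-p)$ is the $S^h$-orthogonal complement of $F^{p+1}$ in $F^p$, and the Hodge metric on it is $(-1)^pS^h$. We call this the signature criterion. It is valid over any ordered field.
\end{para}

\begin{para}\label{orbits}
Let $N_1,\dots,N_k$ be commuting real nilpotent infinitesimal isometries of $S$, and let $F\in\check D$ satisfy $N_jF^p\subset F^{p-1}$. They generate a nilpotent orbit if $\exp(i\sum a_jN_j)F\in D$ whenever all $a_j$ are large. Put $\sigma=\sum\bR_{>0}N_j$. We use the following results.
\begin{enumerate}
\item For a nilpotent orbit, the monodromy weight filtration $W=W(N)$ does not depend on $N\in\sigma$ \cite[Theorem (3.3)]{CK82}. For $N\in\sigma$, the data $(W[w],F,N,S)$ form a polarized mixed Hodge structure in the sense of \cite[Definition (2.26)]{CKS}, by \cite[Theorem (6.16)]{Sch}.
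\item If $W(N)$ does not depend on $N\in\sigma$ and $(N,F)$ generates a nilpotent orbit for one $N\in\sigma$, then $(N_1,\dots,N_k,F)$ generates a nilpotent orbit (\cite[Proposition (4.66)]{CKS}; see \cite[Lemma 2.2]{FN23}).
\item Let $(N_1,\dots,N_k,F)$ generate a nilpotent orbit, and let $\psi:(\bC^r,0)\to(\check D,F)$ be a holomorphic germ, where $r\ge k$. If
\[
\Phi(\zeta)=\exp\Bigl(\sum_{j\le k}\frac{\log\zeta_j}{2\pi i}N_j\Bigr)\psi(\zeta)
\]
is horizontal, then it takes values in $D$ near $0$ \cite[Theorem (2.8)]{CK89}. For bounded $\arg\zeta_j$, the matrix of its Hodge metric in a fixed basis and the inverse matrix are then bounded by a power of $2+\sum_{j\le k}|\log|\zeta_j||$, by the norm estimates of \cite[Theorem (5.21)]{CKS} and \cite{Kas}.
\end{enumerate}
\end{para}

\begin{para}\label{vplh}
For an fs log analytic space $X$, let $\tau:(X^{\log},\cO_X^{\log})\to X$ be the Kato--Nakayama space. A \emph{polarized variation of log Hodge structure} $V$ of weight $w$ on $X$ consists of a real local system $V_{\bR}$ on $X^{\log}$ with unipotent local monodromy, a nondegenerate $(-1)^w$-symmetric form $\langle\ ,\ \rangle$ on it, and a filtration $F$ by subbundles on the vector bundle $V_{\cO}=\tau_\ast(\cO_X^{\log}\otimes V_{\bR})$. One requires
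\[
\langle F^p,F^{w-p+1}\rangle=0,\qquad \nabla F^p\subset\omega^1_X\otimes F^{p-1},
\]
and that $V$ gives a nilpotent orbit at every point \cite[2.3--2.5]{KU}.

Explicitly, let $m\mapsto z^m$ be a chart at $x$ by $Q=(M_X/\cO_X^\ast)_x$, and let $V_0$ be a stalk of $V_{\bR}$ over $x$. The logarithm of the monodromy is a linear map $N$ from $\Hom(Q\gp,\bR)$ to ${\rm End}\,V_0$. In a flat frame we have
\begin{equation}\label{local F}
F=\exp\bigl(N(\log z/2\pi i)\bigr)\psi ,
\end{equation}
where $\psi$ is a holomorphic map from a neighborhood of $x$ to $\check D$. This formula fixes the sign of $N$. The condition at $x$ is that $\exp(iN(y))\psi(x)\in D$ whenever $y(m)$ is large for all $m\in Q\setminus\{0\}$.
\end{para}

\begin{para}\label{ikn}
Let $f:X\to B$ be a proper, log smooth and saturated morphism of fs log analytic spaces. It is flat. By Illusie--Kato--Nakayama \cite[Section 5 and Theorem (6.3)]{IKN}, $R^qf^{\log}_\ast V_{\bR}$ is a local system with unipotent local monodromy, and the natural morphisms
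\begin{equation}\label{rh}
\cO_B^{\log}\otimes R^qf^{\log}_\ast V_{\bR}
\longrightarrow R^qf^{\log}_\ast(V_{\bR}\otimes\omega^{\log}_{X/B})
\longleftarrow \tau^\ast R^qf_\ast(V_{\cO}\otimes\omega_{X/B})
\end{equation}
are isomorphisms. Here $\omega_{X/B}$ is the relative log de Rham complex. In particular, $R^qf_\ast(V_{\cO}\otimes\omega_{X/B})$ is the vector bundle associated with this local system. Its connection is the Gauss--Manin connection. By construction, this connection satisfies Griffiths transversality for the filtration induced by the subcomplexes $F^{p-\bullet}V_{\cO}\otimes\omega^{\bullet}_{X/B}$.
\end{para}

\section{Asymptotic forms}\label{forms}

\begin{para}\label{setting}
Let $P$ be a sharp fs monoid, and let $\ast$ be the point with log structure $\bC^\ast\times P$. We fix a proper, log smooth, saturated and vertical morphism $X\to\ast$, with $X$ of pure dimension $n$. The space $X$ is reduced. We denote by $\hX$ the fiber of $X^{\log}$ over $1\in\ast^{\log}=\Hom(P\gp,S^1)$. The map $\tau:\hX\to X$ is proper, and its fibers are compact tori.

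We recall the local structure (see \cite[I.4, IV.3]{Og}). For $x\in X$, the monoid $Q=(M_X/\cO_X^\ast)_x$ contains $P$, and $Q\gp/P\gp$ is free. Set
\[
T=\Hom(P,\bC),\qquad Z=\Hom(Q,\bC)\times\bC^e
\]
for a suitable $e$, and let $Z_\infty$ be the fiber of the flat map $Z\to T$ over the origin. Then $(X,x)$ is isomorphic over $\ast$ to $(Z_\infty,0)$. We call this a chart centered at $x$. The monomials are denoted by $t^p$ and $z^m$, and the coordinates of $\bC^e$ by $u_k$. The $u_k$ and the $z^{m_j}$, for nonzero generators $m_j$ of $Q$, embed $Z$ in an affine space. Let $U(\varepsilon)$ be the intersection of $Z$ with the polydisc of radius $\varepsilon$.

The complement $Q_0$ of the ideal $(P\setminus\{0\})+Q$ is the union of the faces $E$ of $Q$ with $E\cap P=\{0\}$, because $Z_\infty$ is reduced. The map $Q_0\to Q\gp/P\gp$ is injective by integrality and surjective by verticality. For such a face $E$, let $r_E:Z\to Z_\infty$ be the map which replaces $z^m$ by $0$ for $m\notin E$ and keeps the other coordinates. It preserves $U(\varepsilon)$ and commutes with the action of $\Hom(Q\gp,\bC^\ast)\times\bC^e$.
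\end{para}

\begin{defn}
Let $\sigma$ be the interior of the cone $\Hom(P,\bR_{\ge0})$. A \emph{test sequence} consists of real numbers $s_\nu\ge2$ tending to infinity, points $y_\nu\in\sigma$ such that $y_\nu/s_\nu$ stays in a compact subset of $\sigma$, and a nonprincipal ultrafilter on the index set $\bN$. ``Almost all $\nu$'' refers to this ultrafilter.

A sequence of numbers $(a_\nu)$ is \emph{moderate} if, for some $C$, we have $|a_\nu|\le s_\nu^C$ for almost all $\nu$. It is \emph{negligible} if, for each $C$, we have $|a_\nu|\le s_\nu^{-C}$ for almost all $\nu$. The moderate real sequences modulo the negligible ones form an ordered field $\tR$ containing $\bR$. We set $\tC=\tR(i)$, and denote the classes of $(s_\nu)$ and $(y_\nu)$ by $s$ and $\mathbf y$.
\end{defn}

\begin{para}
We fix a test sequence until the end of Section \ref{harmonic}. Let $Z_\nu$ be the fiber of $Z\to T$ over the point given by $t^p=\exp(-2\pi y_\nu(p))$. For $p\ne0$ these numbers decrease exponentially in $s_\nu$. By verticality every $z^m$ divides some $t^p$. Hence $Z_\nu$ is a torsor under
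\[
G=\Hom(Q\gp/P\gp,\bC^\ast)\times\bC^e,
\]
and for every compact $K\subset Z$ and $m\in Q$ there is a constant $C$ with
\begin{equation}\label{log bound}
\bigl|\log|z^m|\bigr|\le Cs_\nu\qquad\text{on }K\cap Z_\nu .
\end{equation}
We give $Z_\nu$ the flat metric defined by a fixed Hermitian form on $\lie G$. The volumes of $K\cap Z_\nu$ are moderate by \eqref{log bound}. If $K'$ is a neighborhood of $K$, the balls of a fixed small radius centered in $K\cap Z_\nu$ are Euclidean and lie in $K'$. The $G$-invariant holomorphic $1$-forms give a basis of $\omega^1_{Z/T}$.
\end{para}

\begin{lem}\label{near}
Let $z_\nu\in Z_\nu$ be a bounded sequence. Then there is a face $E$ with $E\cap P=\{0\}$ such that $z_\nu-r_E(z_\nu)$ is negligible in the ambient affine space.
\end{lem}
\begin{proof}
Take for $E$ the set of $m\in Q$ such that $(z_\nu^m)$ is nonzero in $\tC$. It is a face because $\tC$ is a field.
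\end{proof}

\begin{para}\label{sheaf}
Let $U\subset Z$ be open. A family of smooth forms on the manifolds $U\cap Z_\nu$ is called moderate (resp.\ negligible) if, for every $k$ and every compact $K\subset U$, its $C^k$-norms on $K\cap Z_\nu$ for the flat metric form a moderate (resp.\ negligible) sequence. The germs along $Z_\infty$ of moderate real families, modulo the negligible ones, form a sheaf $\cA$ of differential graded $\tR$-algebras. Its complexification is $\cA_{\bC}=\bigoplus\cA^{p,q}$.

This sheaf does not depend on the chart. Indeed, a transition between two charts lifts locally to a morphism $Z\to Z'$ of log spaces over $T$. To obtain it, lift the coordinates $u'_k$ and the monomials for a basis of $Q'^{\rm gp}/P\gp$. The lift is a local isomorphism by flatness. Its Jacobian matrix in the invariant frames is holomorphic and invertible, so it preserves moderate and negligible families. Two lifts differ by a map
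\begin{equation}\label{perturbation}
z\longmapsto\exp(v(z))\cdot z ,
\end{equation}
where $v$ is a $\lie G$-valued holomorphic function in the ideal generated by the $t^p$, $p\ne0$. This $v$ is negligible, so \eqref{perturbation} acts trivially on $\cA$ by the mean value theorem. Thus $\cA$ is a sheaf on $X$.

Let $g$ be a smooth function on an open set of the ambient affine space. Its restrictions to the $Z_\nu$ form a moderate family. If $g$ vanishes on $Z_\infty$, then so do its invariant derivatives, and the family is negligible by Lemma \ref{near}. Hence smooth functions on $X$ define sections of $\cA^0$, and $\cA$ is fine. In the same way we get a morphism of complexes $\omega_{X/\ast}\to\cA_{\bC}$, and $\cA^{p,q}=\omega^p_{X/\ast}\otimes_{\cO_X}\cA^{0,q}$.
\end{para}

\begin{prop}\label{gluing}
For large $\nu$ there are compact oriented $C^\infty$-manifolds $X_\nu$, glued from open subsets of the $Z_\nu$ for a fixed finite set of charts, such that $\Gamma(X,\cA)$ is the algebra of moderate families of forms on the $X_\nu$ modulo the negligible ones.
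\end{prop}
\begin{proof}
Regard $\cZ=\coprod_{\nu\le\infty}Z_\nu$ as a closed subset of $Z\times(\bN\cup\{\infty\})$. Call a family $v$ of smooth $\lie G$-valued functions \emph{small} if its $C^k$-norms on compact sets are $O(s_\nu^{-C})$ as $\nu\to\infty$, for all $k$ and $C$. After multiplying $v$ by a cutoff function, the map \eqref{perturbation} is a compactly supported $C^1$-small perturbation of the identity of $Z_\nu$ for large $\nu$. So it is a diffeomorphism, and its inverse is again defined by a small family. Extended by the identity of $Z_\infty$, these maps form a group of germs of homeomorphisms of $\cZ$, stable under conjugation by the lifts in \ref{sheaf}. Call a germ \emph{admissible} if it is the composite of such a germ and a lift.

A \emph{thickening} of an open set $X'\subset X$ is a locally compact Hausdorff space over $\bN\cup\{\infty\}$ with fiber $X'$ over $\infty$, together with local identifications with the spaces $\cZ$ which extend charts of $X$ and have admissible transitions along $X'$. For two thickenings, the germs of admissible isomorphisms form a sheaf of sets on $X'$. It is locally isomorphic to the sheaf of small families, which is soft. Softness is a local property \cite[II.3.4]{God}. Hence this sheaf is soft, and it has a section over every compact set.

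Let $\cX_1,\cX_2$ be thickenings of neighborhoods of compact sets $K_1,K_2\subset X$. By the above there is an isomorphism $\varphi$ between neighborhoods of $K_1\cap K_2$ in $\cX_1$ and in $\cX_2$. Let $O$ be an open neighborhood of $K_1\cap K_2$ which is relatively compact in the domain of $\varphi$. The graph of $\varphi$ over the boundary of $O$ is compact and disjoint from $K_1\times K_2$. Shrink $\cX_j$ around $K_j$ so that $\cX_1\times\cX_2$ misses this compact set, and so that the two open subsets of $X$ meet only inside $O$. Then the graph of $\varphi|_O$ is closed in $\cX_1\times\cX_2$. Gluing along it gives a Hausdorff space, which is a thickening of a neighborhood of $K_1\cup K_2$.

By induction we get a thickening of $X$. Choose a compact neighborhood of $X$ in it, covered by finitely many relatively compact charts. Its boundary misses the fibers over all large $\nu$, so these fibers $X_\nu$ are compact manifolds. The charts orient them. An admissible germ acts on $\cA$ in the same way as the corresponding lift. The assertion on $\Gamma(X,\cA)$ follows by a partition of unity.
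\end{proof}

\begin{para}
Integration over the $X_\nu$ defines a map $\int:\Gamma(X,\cA^{2n})\to\tR$, because the volumes are moderate. It vanishes on exact forms.
\end{para}

\section{Dolbeault cohomology}\label{dolbeault}

\begin{lem}\label{dbar}
The complex $(\cA^{0,\bullet},\dbar)$ is exact in positive degrees. The kernel $\cO^{\rm as}$ of $\dbar$ on $\cA^{0,0}$ consists of the germs of moderate families of holomorphic functions.
\end{lem}
\begin{proof}
We work at the center of a chart. The manifold $U_\nu=U(\varepsilon)\cap Z_\nu$ is Stein, and its canonical bundle is trivial as a Hermitian bundle. The function
\[
\phi=\sum_k|u_k|^2+s_\nu^{-2}\sum_j(\log|z^{m_j}|)^2
\]
and each of its derivatives are bounded independently of $\nu$, by \eqref{log bound}. The eigenvalues of $i\del\dbar\phi$ are at least $cs_\nu^{-2}$ for some $c>0$. By H\"ormander's estimate \cite[VIII.6]{Dem}, every $\dbar$-closed $L^2$ form $\gamma$ of type $(0,q)$ on $U_\nu$, with $q\ge1$, equals $\dbar\beta$ for some $\beta$ with $\|\beta\|_{L^2}\le Cs_\nu\|\gamma\|_{L^2}$. The solution of least norm for the weight $e^{-\phi}$ satisfies $\dbar^{\ast}_\phi\beta=0$. Interior elliptic estimates on balls of fixed radius show that it is moderate (resp.\ negligible) if $\gamma$ and its $L^2$-norm are so.

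Now let $\alpha$ be a moderate family near the closure of $U(\varepsilon)$ such that $\dbar\alpha$ is negligible. Applying the above to $\dbar\alpha$, we change $\alpha$ by a negligible family so that $\dbar\alpha=0$. If $\alpha$ has positive degree, we then apply the above to $\alpha$.
\end{proof}

\begin{para}
To an open subset of $X$ attach the sequences $(g_\nu)$ of holomorphic functions on it whose sup norms on each compact subset are moderate, modulo those whose sup norms are negligible. Let $\cO'$ be the associated sheaf.
\end{para}

\begin{lem}\label{laurent}
There is a canonical isomorphism $\cO'\simeq\cO^{\rm as}$ of $\cO_X\otimes\tC$-modules.
\end{lem}
\begin{proof}
Take a chart centered at $x$, and a homomorphism $m\mapsto|m|$ from $Q$ to $\bN$ which vanishes only at $0$. A bounded holomorphic function $g$ on $U(\varepsilon)\cap Z_\nu$, for $\nu$ large or $\nu=\infty$, has a unique expansion
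\[
\sum_{m\in Q_0,\ k\in\bN^e}c_{m,k}z^mu^k .
\]
For finite $\nu$ this is the Laurent expansion on a connected Reinhardt domain, since $Q_0\simeq Q\gp/P\gp$. For $\nu=\infty$ it is the Taylor expansion.

For each face $E\subset Q_0$, choose a point of $U(\varepsilon)\cap Z_\infty$ at which the $u_k$ and the $z^m$, $m\in E$, do not vanish. The flat map $Z\to T$ is open, so this point is a limit of points of the $Z_\nu$. Cauchy's inequality on the orbits of the compact torus through these points gives
\[
|c_{m,k}|\le C^{|m|+|k|}\sup|g| ,
\]
with $C$ independent of $g$ and $\nu$. Therefore the series converges on some $U(\varepsilon')$ to a function $\widetilde g$ with $\sup|\widetilde g|\le C'\sup|g|$, where $\varepsilon'$ and $C'$ are independent of $g$ and $\nu$.

Define $\cO'\to\cO^{\rm as}$ as follows: extend $(g_\nu)$ locally to a sequence of holomorphic functions on $Z$ with moderate sup norms, and restrict the $\nu$-th term to $Z_\nu$. Such extensions exist by the case $\nu=\infty$, and negligible sequences have negligible extensions. Two extensions give the same result by Cauchy's estimates and Lemma \ref{near}. So the morphism is well defined and independent of the chart. On the stalk at $x$, its inverse is $(g_\nu)\mapsto(\widetilde g_\nu|_{Z_\infty})$.
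\end{proof}

\begin{prop}\label{coherent}
For a vector bundle $\cF$ on $X$, the natural map
\[
\coh^q(X,\cF)\otimes_{\bC}\tC\longrightarrow
\coh^q\bigl(\Gamma(X,\cF\otimes_{\cO_X}\cA^{0,\bullet})\bigr)
\]
is an isomorphism for every $q$.
\end{prop}
\begin{proof}
By Lemmas \ref{dbar} and \ref{laurent}, the target is $\coh^q(X,\cF\otimes\cO')$. Since $X$ is compact, this is the direct limit, over finite Stein coverings, of the \v Cech cohomology of the presheaf of moderate sequences of sections of $\cF$ modulo the negligible ones \cite[II.5.10]{God}.

For such a covering, the \v Cech complex of $\cF$ is a complex of Fr\'echet spaces with finite-dimensional cohomology $\coh^\ast(X,\cF)$. So its differential $\delta$ has closed range. Let $e_j$ be cocycles giving a basis of $\coh^q(X,\cF)$. By the open mapping theorem, for every continuous seminorm $\|\ \|$ there is another one $\|\ \|'$ such that each $q$-cochain $c$ can be written as
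\[
c=\sum a_je_j+\delta b+c',\qquad |a_j|,\|b\|\le\|c\|'+\eta,\quad\|c'\|\le\|\delta c\|'+\eta ,
\]
with $\eta>0$ as small as we wish. Take for $\|\ \|$ the sup norm on a shrinking of the covering. If $(c_\nu)$ is moderate and $(\delta c_\nu)$ is negligible, then on the shrinking $(c_\nu)$ is cohomologous to a $\tC$-linear combination of the $e_j$. This proves the surjectivity.

On any finite Stein covering, the Hahn--Banach theorem gives continuous linear forms on the cochains which kill the coboundaries and are dual to the $e_j$. So if $\sum a_{j,\nu}e_j-\delta b_\nu$ is negligible, then the $a_{j,\nu}$ are negligible. This proves the injectivity.
\end{proof}

\section{The de Rham complex with coefficients}\label{coefficients}

\begin{para}\label{H}
Let $V$ be a polarized variation of log Hodge structure of weight $w$ on $X$, and set $H^q=\coh^q(\hX,V_{\bR})$. For $\zeta\in\Hom(P\gp,\bC)$, the specialization $\log t^p\mapsto2\pi i\zeta(p)$ of \eqref{rh} gives an isomorphism
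\[
H^q\otimes\bC\simeq\coh^q(X,V_{\cO}\otimes\omega_{X/\ast}) .
\]
Let $F$ be the filtration on $H^q\otimes\bC$ obtained for $\zeta=0$. As in \eqref{local F}, the filtration obtained for a general $\zeta$ is $\exp(N_\zeta)F$, where $\zeta\mapsto N_\zeta$ is the logarithm of the monodromy of $H^q$. We have $N_\zeta F^p\subset F^{p-1}$ by \ref{ikn}.
\end{para}

\begin{para}
The space $Z^{\log}$ contains the $Z_\nu$ and the part of $\hX$ lying over the chart. Using open subsets of $Z^{\log}$ in \ref{sheaf}, we obtain a sheaf $\cA^{\log}$ on $\hX$. Smooth functions of the angles $\arg z^m$ are moderate. Partitions of unity therefore show that $\cA^{\log}$ is fine and that $\tau_\ast\cA^{\log}=\cA$.

Local branches of $\log z^m$ are moderate by \eqref{log bound}. Thus $\omega_{X/\ast}\to\cA_{\bC}$ extends to a morphism of differential graded algebras
\begin{equation}\label{log map}
\omega^{\log}_{X/\ast}|_{\hX}\longrightarrow\cA^{\log}_{\bC},
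\end{equation}
which sends $\log t^p$ to $-2\pi\mathbf y(p)$. We set
\[
A=\Gamma(\hX,V_{\bR}\otimes\cA^{\log}).
\]
By \eqref{log map}, its complexification is $A_{\bC}=\Gamma(X,V_{\cO}\otimes_{\cO_X}\cA_{\bC})$. We filter it by
\[
F^pA_{\bC}=\bigoplus_{a,b}\Gamma(X,F^{p-a}V_{\cO}\otimes\cA^{a,b}).
\]
\end{para}

\begin{prop}\label{comparison}
From $E_1$ on, the spectral sequence of $(A_{\bC},F)$ is the Hodge spectral sequence of $V_{\cO}\otimes\omega_{X/\ast}$ tensored with $\tC$. The inclusion $V_{\bR}\subset V_{\bR}\otimes\cA^{\log}$ induces isomorphisms
\[
H^q\otimes_{\bR}\tR\simeq\coh^q(A).
\]
They are compatible with cup products, and they take $\exp(iN_{\mathbf y})F$ to the filtration induced by $F$ on $\coh^q(A_{\bC})$.
\end{prop}
\begin{proof}
The complex $\gr_F^p(V_{\cO}\otimes\omega_{X/\ast})$ is a bounded complex of vector bundles with $\cO_X$-linear differentials, and $\gr_F^pA_{\bC}$ is the complex of global sections of its tensor product with $\cA^{0,\bullet}$. So Proposition \ref{coherent} gives the first assertion. In particular we have a filtered isomorphism
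\[
\coh^q(X,V_{\cO}\otimes\omega_{X/\ast})\otimes\tC\simeq\coh^q(A_{\bC}).
\]
By \eqref{log map}, this map and the map from $H^q\otimes\tC$ both factor through the middle term of \eqref{rh}, specialized at $\zeta=i\mathbf y$. Hence the latter map is an isomorphism with the stated effect on filtrations. It is real and multiplicative because it comes from the inclusion of algebras $\bR\subset\cA^{\log}$.
\end{proof}

\begin{defn}
A \emph{metric} on a locally free $\cA^0_{\bC}$-module is a Hermitian form whose local Gram matrices are invertible and have positive definite representatives.
\end{defn}

The module $\cE=V_{\cO}\otimes_{\cO_X}\cA^0_{\bC}$ has a filtration $F$, a conjugation, and a flat Hermitian form $S^h$ defined by $\langle\ ,\ \rangle$. An extension of $F$ from $Z_\infty$ to $Z$ need not be horizontal. We get around this by comparing it with its pullbacks by the maps $r_E$.

\begin{prop}\label{metric}
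Let $\cE^p$ be the $S^h$-orthogonal complement of $F^{p+1}\cE$ in $F^p\cE$. Then $F^p\cE=\bigoplus_{a\ge p}\cE^a$, the conjugate of $\cE^p$ is $\cE^{w-p}$, and $h=\bigoplus_p(-1)^pS^h|_{\cE^p}$ is a metric on $\cE$.
\end{prop}
\begin{proof}
Take a chart centered at $x$, and let $\psi$ be as in \eqref{local F}. For a face $E\subset Q_0$, consider the multivalued map
\[
\Phi_E(z)=\exp\bigl(N(\log z/2\pi i)\bigr)\psi(r_E(z))
\]
on the part of $U(\varepsilon)$ where no $z^m$ vanishes. Let $\xi$ be a holomorphic vector field in the Lie algebra of $\Hom(Q\gp,\bC^\ast)\times\bC^e$, with first component $\xi'$. Griffiths transversality on $X$ says that $\xi+N(\xi')/2\pi i$ maps sections of $\psi^p$ to sections of $\psi^{p-1}$. Since $r_E$ is equivariant, the same holds for $\psi\circ r_E$. Thus $\Phi_E$ is horizontal.

Take a toric resolution of $Z$, and a point of it over the origin. This point lies in the orbit of a cone whose generators $e_1,\dots,e_k$ have their sum in the interior of $\Hom(Q,\bR_{\ge0})$. Near this point $\Phi_E$ has the form in \ref{orbits}(3), with $N_j=N(e_j)$ and with limit filtration $\exp(N(\zeta))\psi(x)$ for some $\zeta\in\Hom(Q\gp,\bC)$. These data generate a nilpotent orbit by the condition at $x$ in \ref{vplh}. The fiber over the origin is compact, and there are finitely many faces. So for small $\varepsilon$ every $\Phi_E$ takes values in $D$. For bounded arguments, its Hodge metric and the inverse are bounded on $U(\varepsilon)\cap Z_\nu$ by a power of $s_\nu$, by \ref{orbits}(3) and \eqref{log bound}.

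Extend $\psi$ to a holomorphic map from $U(\varepsilon)$ to $\check D$, and choose a holomorphic frame $v_j(z)$ of $V_0\otimes\bC$ adapted to it. Let $M_p(z)$ be the Gram matrix of $S^h$ on those vectors $\exp(N(\log z/2\pi i))v_j(z)$ which span $F^p$. It is single-valued and moderate. Let $K\subset U(\varepsilon)$ be a closed polydisc neighborhood of the origin in $Z$, let $z_\nu\in K\cap Z_\nu$, and choose $E$ by Lemma \ref{near}. Replacing $v_j(z_\nu)$ by $v_j(r_E(z_\nu))$ changes $M_p(z_\nu)$ negligibly. The new matrix is a Gram matrix of $S^h$ on $\Phi_E^p(z_\nu)$. It has the signature prescribed in \ref{signature}. The absolute value of its determinant is the Gram determinant for the Hodge metric, so it is at least a power of $s_\nu^{-1}$. Hence $M_p(z_\nu)$ has the prescribed signature for almost all $\nu$, and its inverse is moderate.

Apply this with $z_\nu$ a point where $M_p$ fails to have the prescribed signature, if there is one, and otherwise a point where $|\det M_p|$ is minimal. We find that both conclusions hold uniformly on $K\cap Z_\nu$. The proposition now follows from the signature criterion, because the orthogonal projections onto the $F^p$ are expressed by moderate matrices and the $M_p^{-1}$.
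\end{proof}

\section{Harmonic forms}\label{harmonic}

\begin{defn}
An \emph{asymptotic K\"ahler form} is a closed real element $\varpi$ of $\Gamma(X,\cA^{1,1})$ which is the form of a metric on the dual of $\cA^{1,0}$.
\end{defn}

\begin{para}\label{inner}
Assume that such a form $\varpi$ is given. Together with $h$ and $\int$, it defines a $\tC$-valued inner product on $A_{\bC}$. This inner product is positive definite. Indeed, on balls of fixed radius we have interpolation inequalities
\[
\|\alpha\|_{C^k}\le C_k\|\alpha\|_{L^2}^{\theta_k}\|\alpha\|_{C^{k+1}}^{1-\theta_k},\qquad\theta_k>0,
\]
so a moderate family with negligible $L^2$-norm is negligible. Let $d$ be the differential of $A_{\bC}$, let $d^\ast$ be its formal adjoint, and set $\Delta=dd^\ast+d^\ast d$.
\end{para}

\begin{lem}\label{decomposition}
We have $A_{\bC}=\kernel\Delta\oplus\Delta A_{\bC}$.
\end{lem}
\begin{proof}
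The two summands are orthogonal. By \ref{inner}, an element of $\kernel\Delta$ is killed by $d$ and $d^\ast$, and it is zero if it is exact. So $\kernel\Delta$ has finite dimension over $\tC$ by Proposition \ref{comparison}.

We represent the data on the manifolds $X_\nu$. A partition of unity gives Riemannian metrics representing the metric of $\varpi$. Local orthonormal frames and a partition $\sum\chi_a^2=1$ identify $\cE$ isometrically with the image of a Hermitian idempotent matrix over $\Gamma(X,\cA^0_{\bC})$. Represent it by Hermitian matrices $\pi_\nu$. Since $\pi_\nu^2-\pi_\nu$ is negligible, $\pi_\nu$ differs negligibly from its spectral projection for the eigenvalues near $1$. The images of these projections are Hermitian bundles on the $X_\nu$ which represent $\cE$. By a partition of unity we give them connections, not necessarily flat, which represent the connection of $\cE$. The associated Laplacians $\Delta_\nu$ are nonnegative self-adjoint elliptic operators representing $\Delta$. Their coefficients and ellipticity constants are moderate. The constants in the interior estimates depend polynomially on these quantities. Thus, for every $k$ and almost all $\nu$, the Sobolev norms satisfy
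\begin{equation}\label{elliptic}
\|\beta\|_{k+2}\le s_\nu^{C_k}\bigl(\|\Delta_\nu\beta\|_k+\|\beta\|_0\bigr).
\end{equation}

Let $\lambda_{1,\nu}\le\lambda_{2,\nu}\le\cdots$ be the eigenvalues of $\Delta_\nu$, with orthonormal eigenforms $e_{j,\nu}$. If $(\lambda_{j,\nu})_\nu$ is negligible, then $(e_{j,\nu})_\nu$ is moderate by \eqref{elliptic} and defines an element of $\kernel\Delta$. These elements are orthonormal, so this happens only for finitely many indices $j=1,\dots,r$. Since we work with an ultrafilter, there is a constant $C$ such that $\lambda_{j,\nu}\ge s_\nu^{-C}$ for all $j>r$, for almost all $\nu$.

Given a moderate family $\alpha_\nu$, let $\alpha'_\nu$ be its projection onto the span of $e_{1,\nu},\dots,e_{r,\nu}$. Then $\alpha_\nu-\alpha'_\nu=\Delta_\nu\beta_\nu$ with $\|\beta_\nu\|_0\le s_\nu^C\|\alpha_\nu\|_0$. The family $\beta_\nu$ is moderate by \eqref{elliptic}, and $(\alpha'_\nu)$ lies in $\kernel\Delta$.
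\end{proof}

\begin{thm}\label{package}
Suppose that an asymptotic K\"ahler form $\varpi$ exists. Then we have the following.
\begin{enumerate}
\item The spectral sequence of $(A_{\bC},F)$ degenerates at $E_1$, and $(\coh^q(A),F)$ is a Hodge structure of weight $q+w$ over $\tR$.
\item The operator $L=\varpi\wedge$ has type $(1,1)$, and $L^j:\coh^{n-j}(A)\to\coh^{n+j}(A)$ is bijective for $j\ge0$.
\item For $q\le n$, the form $\epsilon(q)\int\langle\alpha\wedge\beta\rangle\wedge\varpi^{n-q}$ polarizes the kernel of $L^{n-q+1}$ in $\coh^q(A)$.
\end{enumerate}
\end{thm}
\begin{proof}
We follow Deligne's argument for variations of Hodge structure \cite[Section 2]{Zu}. Give $\cE^p\otimes\cA^{a,b}$ the type $(p+a,w-p+b)$. The connection of $\cE$ preserves $S^h$ and maps $F^p$ to $F^{p-1}\otimes\cA^{1,0}+F^p\otimes\cA^{0,1}$. Hence it equals $\nabla^u+\theta+\theta^\ast$, where $\nabla^u$ is unitary for $h$ and preserves each $\cE^p$, and $\theta$ maps $\cE^p$ to $\cE^{p-1}\otimes\cA^{1,0}$. Thus $d=D'+D''$, where
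\[
D'=(\nabla^u)^{1,0}+\theta^\ast,\qquad D''=(\nabla^u)^{0,1}+\theta
\]
have types $(1,0)$ and $(0,1)$. The complex $(A_{\bC},D'')$ is $\gr_FA_{\bC}$.

Let $\Lambda$ be the adjoint of $L$. On a Hermitian manifold, the identities
\[
[\Lambda,D'']=-iD'^\ast,\qquad[\Lambda,D']=iD''^\ast
\]
hold for any unitary connection and any $\theta$, up to operators of order zero which are linear in the differential of the fundamental form. Apply this to representatives in a chart, for the complex structure of $Z_\nu$. The error terms are negligible, so the identities hold on $A_{\bC}$.

Together with $d^2=0$, they imply $\Delta=2(D''D''^\ast+D''^\ast D'')$, and that $\Delta$ commutes with $L$ and $\Lambda$. By Lemma \ref{decomposition}, $\kernel\Delta$ is therefore isomorphic to the cohomology of both $d$ and $D''$. It is stable under the type decomposition and under conjugation. This gives (1). The pointwise Lefschetz decomposition and Hodge--Riemann relations, applied to elements of $\kernel\Delta$, give (2) and (3) by \ref{inner}.
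\end{proof}

\section{K\"ahler classes}\label{classes}

\begin{defn}
A class $\kappa\in\coh^2(\hX,\bR)$ is \emph{asymptotically K\"ahler} if it is invariant under the monodromy and if, for every test sequence, its image in $\coh^2(\Gamma(X,\cA))$ contains an asymptotic K\"ahler form.
\end{defn}

\begin{para}\label{kahler}
We use the usual notion of a K\"ahler form on the complex space $X$. It is given by smooth strictly plurisubharmonic functions $\phi_a$ on the members of an open covering, such that each $\phi_a-\phi_b$ is the real part of a holomorphic function $g_{ab}$. The \v Cech--de Rham procedure, applied to $i\del\dbar\phi_a$, produces a constant multiple of the real cocycle $\delta({\rm Im}\,g_{ab})$. Its class in $\coh^2(X,\bR)$ is called a \emph{K\"ahler class} of $X$. Such a class maps to zero in $\coh^2(X,\cO_X)$. The first Chern class of an ample invertible sheaf is an example.
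\end{para}

\begin{prop}\label{kahler is asymptotic}
The pullback to $\hX$ of a K\"ahler class of $X$ is asymptotically K\"ahler.
\end{prop}
\begin{proof}
The pullback is monodromy invariant because it extends to $X^{\log}$. By \ref{sheaf}, the forms $i\del\dbar\phi_a$ glue to an element $\varpi_0$ of $\Gamma(X,\cA^{1,1})$. The procedure in \ref{kahler} takes place in $\cA$, so $\varpi_0$ represents the given class. In a chart we may extend $\phi_a$ to a strictly plurisubharmonic function on an open set of the ambient affine space. Then $\varpi_0$ dominates a fixed positive multiple of the Euclidean form. It remains to make it large enough in the directions $\dlog z^m$.

Take finitely many charts and smooth functions $\chi_a$ on $X$, compactly supported in them, with $\sum\chi_a^2=1$. Let $\rho_{a,j}=\log|z^{m_j}|$ in the $a$-th chart, and set
\[
\phi=s^{-2}\sum_{a,j}\chi_a^2\rho_{a,j}^2\in\Gamma(X,\cA^0).
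\]
For a real smooth function $\chi$ and a pluriharmonic function $\rho$, the Cauchy--Schwarz inequality gives
\[
i\del\dbar(\chi^2\rho^2)\ge\chi^2\,i\del\rho\wedge\dbar\rho
+\rho^2\bigl(i\del\dbar(\chi^2)-16\,i\del\chi\wedge\dbar\chi\bigr).
\]
The functions $\rho_{a,j}/s$ are bounded by \eqref{log bound}. Hence, for a small real number $c>0$, local representatives satisfy
\[
\varpi_0+c\,i\del\dbar\phi\ \ge\ \frac12\varpi_0
+cs^{-2}\sum_{a,j}\chi_a^2\,i\del\rho_{a,j}\wedge\dbar\rho_{a,j}.
\]
Near each point some $\chi_a^2$ has a positive lower bound. The forms $\del\rho_{a,j}$ and $du_k$ of that chart span the invariant $(1,0)$-forms. So the right hand side dominates a fixed positive multiple of $s^{-2}$ times the flat metric. Thus $\varpi_0+c\,i\del\dbar\phi$ is an asymptotic K\"ahler form.
\end{proof}

\begin{exa}\label{hopf}
Let $Y$ be a compact K\"ahler log deformation with smooth components, smoothable or not, and let $Y_1,Y_2$ be two components which meet. Let $m_a\in M_Y$ be local lifts of the section of $M_Y/\cO_Y^\ast$ defined by $Y_1$. Form the $\bC^\ast$-bundle whose fiber coordinates $\xi_a$ satisfy $\xi_am_a=\xi_bm_b$. Let $X$ be its quotient by $2^{\bZ}$, with the log structure pulled back from $Y$. Then $X$ is a compact log deformation.

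The section $m=\xi_am_a$ of $M_X$ is well defined up to $2^{\bZ}$, and $\dlog m$ completes a local basis of $\omega^1_{Y/\ast}$ to one of $\omega^1_{X/\ast}$. If $\varpi_Y$ is the form given by Proposition \ref{kahler is asymptotic}, then
\[
\varpi_Y+d\log|m|\wedge d\arg m
\]
is an asymptotic K\"ahler form on $X$. The local branches of $\log|m|$ and of $\arg m$ differ by constants independent of $\nu$, which define two classes in $\coh^1(X^{\log},\bR)$. So $X$ has an asymptotically K\"ahler class.

On the other hand, the bundle has Chern class $\pm[Y_1\cap Y_2]\ne0$ in $\coh^2(Y_2,\bR)$. So the component of $X$ over $Y_2$ has the odd first Betti number $b_1(Y_2)+1$. If $Y$ is a cycle of two rational curves, both components of $X$ are Hopf surfaces.
\end{exa}

\begin{exa}\label{torus}
We use Mumford's construction \cite{Mum} with a nonsymmetric period matrix. Triangulate $\bR^2$ by the lines on which $x_1$, $x_2$ or $x_1+x_2$ is an integer. The cone over this triangulation defines a smooth toric threefold with torus coordinates $(z_1,z_2,t)$. Let $\bZ^2$ act on it by multiplying $(z_1,z_2)$ by $(t^3,2)$ and by $(2^{-1},t^3)$. The action on the triangulation is the translation by $3\bZ^2$. The action on $(\log|z_1|,\log|z_2|)/\log|t|$ is the translation by a lattice which tends to $3\bZ^2$ as $t\to0$. So over a small disc the action is free and properly discontinuous, and the quotient is a proper semistable degeneration of complex tori.

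The central fiber $Y$ consists of nine del Pezzo surfaces of degree six. Their anticanonical classes have degree one on every double curve. The Mayer--Vietoris spectral sequence has $E_2^{2,1}=E_2^{3,0}=0$. Hence there is a class in $\coh^2(Y,\bZ)$ which is ample on every component.

The space $H^1$ has a basis $a_1,a_2,b_1,b_2$ with $Na_j=3b_j$ and $Nb_j=0$. Its subspace $F^1$ is spanned by the classes of $\dlog z_j/2\pi i$, which are
\[
v_1=a_1+ic\,b_2,\qquad v_2=a_2-ic\,b_1,\qquad c=\frac{\log2}{2\pi}.
\]
Suppose that a real form $S$ polarizes this mixed Hodge structure. Invariance under $N$ gives $S(b_1,b_2)=0$, and positivity gives $S(a_j,b_j)>0$. But then
\[
S(v_1,v_2)=S(a_1,a_2)-ic\bigl(S(a_1,b_1)+S(a_2,b_2)\bigr)\ne0 ,
\]
which contradicts $S(F^1,F^1)=0$. So $(H^1,F,N)$ has no polarization.
\end{exa}

\section{Main results}\label{results}

\begin{para}\label{pairing}
Let $X\to\ast$ be as in \ref{setting}, let $V$, $H^q$, $F$ and $N_y$ be as in \ref{H}, and let $\kappa$ be an asymptotically K\"ahler class. Set $l=\kappa\cup$. By Proposition \ref{comparison} and Theorem \ref{package}, the map $l^j:H^{n-j}\to H^{n+j}$ becomes bijective over $\tR$. Hence it is bijective.

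In particular, $\kappa^n$ identifies $\coh^0(\hX,\bR)$ with $\coh^{2n}(\hX,\bR)$. We define $\tr:\coh^{2n}(\hX,\bR)\to\bR$ by sending the restriction of $\kappa^n$ to each connected component to $1$. Let $S_q$ be the form on $H^q$ for which the Lefschetz decomposition is orthogonal and
\[
S_q(l^ja,l^jb)=\epsilon(q-2j)\tr\bigl(\langle a\cup b\rangle\cup\kappa^{n-q+2j}\bigr)
\]
for primitive $a,b\in H^{q-2j}$, where $j\ge\max(0,q-n)$. This form is invariant under the monodromy. It is defined over $\bQ$ if $V_{\bR}$, $\langle\ ,\ \rangle$ and $\kappa$ are.
\end{para}

\begin{thm}\label{main}
Let $X$ be proper, log smooth, saturated and vertical over an fs log point, of pure dimension $n$. Let $\kappa$ be a K\"ahler class of $X$, or more generally an asymptotically K\"ahler class. Let $V$ be a polarized variation of log Hodge structure of weight $w$ on $X$. Then we have the following.
\begin{enumerate}
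\item The Hodge spectral sequence of $V_{\cO}\otimes\omega_{X/\ast}$ degenerates at $E_1$.
\item We have $lF^p\subset F^{p+1}$, and $l^j:(H^{n-j},F)\to(H^{n+j},F[j])$ is a filtered isomorphism for every $j\ge0$.
\item The filtration $W=W(N_y)$ of $H^q$ does not depend on $y\in\sigma$, and
\[
(H^q,W[q+w],F,N_y,S_q)
\]
is a polarized mixed Hodge structure for every $q$ and every $y\in\sigma$. Moreover, the whole monodromy cone and $F$ generate a nilpotent orbit.
\end{enumerate}
\end{thm}
\begin{proof}
Take any test sequence, and an asymptotic K\"ahler form $\varpi$ in the class $\kappa$. Assertion (1) follows from Proposition \ref{comparison} and Theorem \ref{package}. They also give (2) for the filtration $\exp(iN_{\mathbf y})F$ over $\tC$. Since $l$ commutes with $N_{\mathbf y}$, we obtain (2) for $F$.

For (3) we may assume that $X$ is connected. Then $\hX$ is connected, and $\int$ is $\tr$ multiplied by the positive element $\int\varpi^n$ of $\tR$. By Theorem \ref{package}, the form $S_q$ polarizes the Hodge structure $\exp(iN_{\mathbf y})F$ over $\tR$. As $N_{\mathbf y}$ is an infinitesimal isometry, $F$ lies in the compact dual $\check D$ for $S_q$.

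The Gram matrices of $S_q^h$ on $\exp(iN_y)F^p$ are polynomials in $y$. A nondegenerate Hermitian matrix over $\tC$ has the same signature as almost all terms of a representing sequence, as one sees by diagonalizing it. The signature criterion therefore gives
\[
\exp(iN_{y_\nu})F\in D\qquad\text{for almost all }\nu .
\]
This holds for every test sequence. Hence, for each compact $K\subset\sigma$, there is $a_0$ such that $\exp(iaN_y)F\in D$ for all $y\in K$ and $a\ge a_0$. Otherwise a sequence of counterexamples would give a test sequence.

Take for $K$ the segment joining two points $y',y''$ of $\sigma$. We find that $(N_{y'},N_{y''},F)$ generates a nilpotent orbit. Any two points of $\sigma$ lie in the relative interior of such a segment. So \ref{orbits}(1) shows that $W(N_y)$ is constant on $\sigma$, and that we have polarized mixed Hodge structures. The last assertion follows from \ref{orbits}(2).
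\end{proof}

\begin{rmk}
For a projective log deformation, $V=\bQ$ and an ample class, we recover \cite[Theorem 8.16]{F14}, up to a positive factor in the trace on each connected component. The identification of the data in \cite{F14} with those on $\hX$ is given in \cite{FN15} and \cite[Section 4]{FN20}.
\end{rmk}

\begin{cor}\label{criterion}
Let $X$ be as in \ref{setting}, with smooth irreducible components. Let $\kappa\in\coh^2(X,\bR)$ restrict to a K\"ahler class on each component. Then the following are equivalent.
\begin{enumerate}
\item The conclusions of Theorem \ref{main} hold for $\kappa$ and every $V$.
\item They hold for $\kappa$ and $V=\bR$.
\item The image of $\kappa$ in $\coh^2(X,\cO_X)$ is zero.
\end{enumerate}
\end{cor}
\begin{proof}
Clearly (1) implies (2). Under (2) we have $\kappa=l(1)\in F^1$, which gives (3). Under (3), $\kappa$ comes from the first cohomology of the sheaf $\cO_X/\bR$ of pluriharmonic functions. So it is the class of a smooth $(1,1)$-form with local potentials. On each component this form is $\del\dbar$-cohomologous to a K\"ahler form, by the $\del\dbar$-lemma. A $\del\dbar$-class which is K\"ahler on two compact analytic subsets is K\"ahler on their union \cite[Proposition 3.3]{DP}. Hence $\kappa$ is a K\"ahler class of $X$, and (1) follows.
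\end{proof}

\begin{para}\label{relative setting}
Finally, let $f:X\to B$ be a proper, log smooth, saturated and vertical morphism of fs log analytic spaces, of pure relative dimension $n$. The base $B$ is arbitrary and may be nonreduced. Let $\kappa$ be a global section of $R^2f^{\log}_\ast\bR$. By \eqref{rh} it defines a section of $R^2f_\ast\omega_{X/B}$. We assume that
\begin{enumerate}
\item the image of $\kappa$ in $R^2f_\ast\cO_X$ is zero,
\item for every $b\in B$, the class $\kappa$ is asymptotically K\"ahler on the fiber over $b$, for some splitting of the log structure of $b$.
\end{enumerate}
These conditions hold for the class of a $(1,1)$-form with local potentials on $X$ which is K\"ahler on every fiber, by Proposition \ref{kahler is asymptotic}. Thus they hold for K\"ahler morphisms, and in particular for projective ones.
\end{para}

\begin{thm}\label{relative}
In the situation of \ref{relative setting}, let $V$ be a polarized variation of log Hodge structure of weight $w$ on $X$. Then the Hodge spectral sequence of $Rf_\ast(V_{\cO}\otimes\omega_{X/B})$ degenerates at $E_1$, and its terms are locally free and commute with base change. For every $q$, the data
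\[
\bigl(R^qf^{\log}_\ast V_{\bR},\ R^qf_\ast(V_{\cO}\otimes\omega_{X/B}),\ F,\ S_q\bigr)
\]
form a polarized variation of log Hodge structure of weight $q+w$ on $B$.
\end{thm}
\begin{proof}
We use the length argument of Deligne \cite{Del}. Put $\cF^p=\gr_F^p(V_{\cO}\otimes\omega_{X/B})$. Since $f$ is flat and proper, $Rf_\ast\cF^p$ is a perfect complex whose formation commutes with base change. Fix $b\in B$, and let $r_q$ be the rank of $R^qf^{\log}_\ast V_{\bR}$ near $b$. Let $B'$ be an infinitesimal neighborhood of $b$, of length $\ell$, with the induced log structure. Let $X'$ and $X_b$ be the inverse images of $B'$ and $b$. By \ref{ikn} over $B'$ and by Theorem \ref{main}(1),
\[
\ell r_q\le\sum_p{\rm length}\,\coh^q(X',\cF^p|_{X'})
\le\ell\sum_p\dim\coh^q(X_b,\cF^p|_{X_b})=\ell r_q .
\]
So both inequalities are equalities. Represent $Rf_\ast\cF^p$ near $b$ by a finite free complex whose differentials vanish at $b$. The second equality shows that they vanish on every $B'$, hence near $b$. Thus the $E_1$-terms are locally free and commute with base change. The first equality gives the degeneracy over every $B'$. By induction on $r$, each $d_r$ vanishes on every $B'$, hence near $b$. In particular, $F$ is a filtration by subbundles.

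The maps $l^j$ are isomorphisms of local systems, by proper base change and \ref{pairing}. So $\tr$ and $S_q$ are defined on $B^{\log}$. By \ref{relative setting}(1), $\kappa$ lies in $F^1$, and $l$ maps $F^p$ to $F^{p+1}$. The $l^j$ are filtered isomorphisms because they are so at each point. Hence the Lefschetz decomposition is compatible with $F$. Since $F^{n+1}R^{2n}f_\ast\omega_{X/B}=0$, we obtain $S_q(F^p,F^{q+w-p+1})=0$. Griffiths transversality holds by \ref{ikn}. At every point we have a nilpotent orbit by Theorem \ref{main}(3).
\end{proof}

\begin{rmk}
Verticality cannot be dropped: for $\mathbb P^1$ with the log structure at two points, over the trivial log point, $H^1$ has dimension one. For non-exact morphisms even the local freeness fails \cite[Remark 2.3.1]{FN20}. We have not treated the mixed theory for non-vertical morphisms, nor the Kummer \'etale formulation, which allows non-saturated exact morphisms and quasi-unipotent coefficients.
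\end{rmk}

\end{document}
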